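# Quenched cut-off for Glauber dynamics of the Ising model on random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber dynamics of the ferromagnetic Ising model on a uniformly random $d$-regular graph with $n$ vertices, in the quenched setting. We prove cut-off at $c_\star n\log n+O(n)$ in the whole interior of the tree uniqueness regime, that is, when $\beta<\beta_c$ or $|B|>\hat B_c(\beta)$. The constant is deterministic: $1/(2c_\star)$ is the exponential rate at which the dynamics on the infinite regular tree forgets its initial state. This confirms a prediction of Can, van der Hofstad and Kumagai. The range is sharp apart from the critical curve, since mixing is exponentially slow when $|B|<\hat B_c(\beta)$. We also obtain cut-off with a window of order $n$ on every graph of bounded degree $d$ when $d\tanh\beta<1$, for any external field.

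## 1. Introduction

The Glauber dynamics of the Ising model is a basic example in the theory of mixing times. Peres conjectured that on transitive graphs it has cut-off whenever it mixes in $O(n\log n)$ steps [9, Conjecture 1]. Cut-off is known up to the critical temperature on the complete graph [9] and on lattices [10]. The lattice proofs rely on the subexponential growth of balls, which fails on sparse random graphs.

Can, van der Hofstad and Kumagai [3] studied random regular graphs in an external field. Their annealed measure is a generalized Curie–Weiss model, and for it they proved cut-off in the uniqueness regime of the regular tree. For the quenched measure, where the graph is fixed, they obtained the upper bound $O(n\log n)$ and predicted cut-off as well [3, Section 1.5]. We prove this prediction. Our contributions are the following.

- **(a)** We prove quenched cut-off in the uniqueness regime, including low temperatures with a large field. We locate the mixing time up to $O(n)$.
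- **(b)** We show that on any graph of bounded degree, cut-off follows from the decay of a single disagreement between two coupled chains.
- **(c)** We prove this decay on locally tree-like graphs up to the uniqueness threshold, uniformly in the initial configuration.

Sections 1.1 and 1.2 define the model, and Section 1.3 recalls earlier work. The results are stated in Section 1.4 and discussed in Section 1.5.

### 1.1. Random regular graphs

Fix $d\ge3$, and let $G_n$ be a uniformly random simple $d$-regular graph on $n$ vertices. We write whp for "with probability tending to one". The configuration model is simple with probability bounded away from zero [7, Chapter 7]. Exploring balls in that model gives two standard facts.

- **(G1)** For fixed $R$, whp every ball of radius $R$ in $G_n$ contains at most one cycle.
- **(G2)** For any sequence $\ell=\ell_n$, whp at most $d^{2\ell}\log n$ balls of radius $\ell$ fail to be trees.

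### 1.2. Ising model and Glauber dynamics

Let $G=(V,E)$ be a simple graph with $n$ vertices and degrees at most $d$. For $\beta\ge0$ and $B\in\mathbb R$, the Ising measure on $\{\pm1\}^V$ is
$$\mu(\sigma)\propto\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v+B\sum_{v\in V}\sigma_v\Big).$$
Given the other spins, the spin at $v$ is $+$ with probability
$$p_v(\sigma)=\tfrac12\Big(1+\tanh\big(B+\beta\textstyle\sum_{w\sim v}\sigma_w\big)\Big)\in[p_0,1-p_0],\qquad p_0=\tfrac12\big(1-\tanh(|B|+\beta d)\big).$$
One step of the Glauber dynamics resamples the spin at a uniform vertex from this law. Let $d_n(k)$ be the worst-case total variation distance from $\mu$ after $k$ steps, and let $t_{\rm mix}(\varepsilon)=\min\{k:d_n(k)\le\varepsilon\}$.

The proofs use continuous time. Each vertex has a rate-one Poisson clock, and each ring carries an independent uniform mark $U\in[0,1]$. At a ring of $v$, its spin becomes $+$ if $U\le p_v$ and $-$ otherwise. We call the rings and marks the *inputs*. Let $X_t^x$ be the chain started from $x$, let $P_t$ be its semigroup, and let $\mathsf d(t)$ be its worst-case distance from $\mu$. Chains with the same inputs preserve the coordinatewise order. With $X^\pm$ started from the two constant configurations, set
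$$m_t(u)=\mathbb P\big(X_t^+(u)\ne X_t^-(u)\big),\qquad t_m=\inf\{t:\|m_t\|_2\le1\},$$
where $\|m_t\|_2^2=\sum_um_t(u)^2$.

Finally, let $\psi(h)=\operatorname{atanh}(\tanh\beta\tanh h)$ and
$$\beta_c=\operatorname{atanh}\frac1{d-1},\qquad \hat B_c(\beta)=\max_{h\ge0}\big[(d-1)\psi(h)-h\big].$$
Thus $\hat B_c$ is the critical field for uniqueness on the $d$-regular tree $\mathbb T_d$, and it vanishes for $\beta\le\beta_c$. It equals the annealed critical field by [3, Proposition 1.5]. We work in the regime
$$\beta<\beta_c\qquad\text{or}\qquad |B|>\hat B_c(\beta).\tag{U}$$

### 1.3. Previous results on mixing and cut-off

The order of the quenched mixing time is known away from the critical curve.

**Theorem 1.1 (Fast and slow mixing).** *On $G_n$, whp, $t_{\rm mix}(1/4)=O(n\log n)$ if $\beta<\beta_c$ [13], or if $\beta>\beta_c$ and $|B|>\hat B_c(\beta)$ [3, Theorem 1.4]. If $|B|<\hat B_c(\beta)$, then $t_{\rm mix}(1/4)=e^{\Theta(n)}$ whp [8, Theorem 1.2].*

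The closest result on cut-off is due to Lubetzky and Sly, who introduced the time $t_m$.

**Theorem 1.2 (Cut-off at high temperature [11, Theorem 1]).** *There is an absolute constant $\kappa_0>0$ such that, for $B=0$ and $\beta<\kappa_0/d$, the continuous-time dynamics on any sequence of graphs of maximum degree $d$ has cut-off at $t_m$ with a window $O(1)$.*

Pedrotti and Salez gave another proof of cut-off on bounded-degree graphs in a perturbative high-temperature regime, using curvature [14]. They also bounded cut-off windows by a local Poincaré constant [15]. To our knowledge, no earlier result gives quenched cut-off on $G_n$ up to $\beta_c$, or throughout $|B|>\hat B_c(\beta)$.

### 1.4. Main results

#### 1.4.1. Random regular graphs

Let $m_t^{\mathbb T}$ be the probability that the all-plus and all-minus chains on $\mathbb T_d$ disagree at a given vertex at time $t$.

**Theorem 1.3 (Quenched cut-off).** *Assume (U). There are constants $\gamma_\star\in(0,1]$ and $C$, depending only on $d,\beta,B$, such that the following hold.*

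*(i) For all $t\ge0$, $\;C^{-1}e^{-\gamma_\star t}\le m_t^{\mathbb T}\le Ce^{-\gamma_\star t}$.*

*(ii) Let $c_\star=1/(2\gamma_\star)$. For every $\varepsilon\in(0,1)$, whp the Glauber dynamics on $G_n$ satisfies*
$$\big|t_{\rm mix}(\varepsilon)-c_\star n\log n\big|\le Cn\log\frac1{\varepsilon(1-\varepsilon)}.$$

#### 1.4.2. Graphs of bounded degree

Write $x^{+v}$ and $x^{-v}$ for $x$ with the spin at $v$ set to $+$ and $-$. Define the matrix
$$\bar k_t(v,u)=\max_x\mathbb P\big(X_t^{x^{+v}}(u)\ne X_t^{x^{-v}}(u)\big),$$
and define $\underline k_t$ in the same way with the minimum. We use the following contraction condition, a form of path coupling [2] at a fixed time $T_0$:
$$\text{all row sums and column sums of }\bar k_{T_0}\text{ are at most }\tfrac1{16}.\tag{C}$$

**Theorem 1.4 (Contraction implies cut-off).** *Suppose that $G$ satisfies (C). There is a constant $C$, depending only on $d,\beta,B,T_0$, such that*
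$$1-\frac{C}{\|m_t\|_2^2}\le\mathsf d(t)\le C\|m_t\|_2\qquad\text{for all }t\ge0.\tag{1.1}$$
*Moreover, $t_m\ge\frac12\log n$, and for every $\varepsilon\in(0,1)$ and all large $n$,*
$$|t_{\rm mix}(\varepsilon)-nt_m|\le Cn\log\frac1{\varepsilon(1-\varepsilon)}.\tag{1.2}$$

**Theorem 1.5 (Contraction).**

*(i) If $d\tanh\beta<1$, then there is $T_0=T_0(d,\beta)$ such that (C) holds on every graph with degrees at most $d$, for every $B$.*

*(ii) Assume (U). There are $T_0$ and $R_0$, depending only on $d,\beta,B$, such that (C) holds on every $d$-regular graph in which each ball of radius $R_0$ contains at most one cycle.*

### 1.5. Discussion

**Method.** We write the gradient of $P_tg$ as a sum over walks, each with a nonnegative weight that depends on the spins near the walk. This is a discrete relative of the Helffer–Sjöstrand representation [6]. The upper bound in (1.1) would be immediate if the weights were independent of $X_0$ and $X_t$. We show that they are, up to constant factors.

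The weights live on exponentially rare events, so ordinary coupling estimates do not suffice. We use instead that small disagreement sets die out even conditionally on a whole trajectory, while large ones are rarer still. The resulting estimates are in the spirit of ratio weak mixing [1].

**The critical curve.** Theorems 1.1 and 1.3 leave out the curve $\beta\ge\beta_c$, $|B|=\hat B_c(\beta)$, which we do not treat. At its endpoint $(\beta_c,0)$ the mixing time is at least of order $n^{3/2}$ [17].

**General graphs.** For fixed $d$, Theorems 1.4 and 1.5(i) extend Theorem 1.2 to all of $d\tanh\beta<1$ and to all fields. Unlike in [11], our constants depend on $d$. We do not know whether (C) holds on all graphs of degree at most $d$ when $1/d\le\tanh\beta<1/(d-1)$.

**Organisation of the proof.** Section 2 gives the representation of gradients. Theorems 1.4, 1.5 and 1.3 are proved in Sections 3, 4 and 5, respectively. Positive constants $c,C$ may change from line to line, and never depend on $n$ or on the initial state.

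## 2. Preliminaries: disagreement paths and gradients

Write $|u-v|$ for graph distance, and $A_r$ for the set of vertices within distance $r$ of $A$. Inequalities between vectors or matrices are entrywise, and $\mathbf 1$ and $m_t$ are row vectors. The matrix
$$H(v,u)=(2d)^{-|u-v|}$$
has row and column sums at most $2$.

### 2.1. Disagreement paths

A ring is *oblivious* if its mark is at most $p_0$ or larger than $1-p_0$. Its outcome then does not depend on the configuration. A vertex is *frozen* if its rings are ignored.

Consider two chains that share their inputs in a space-time region. If they disagree at a vertex just after it rings, then the ring was not oblivious and they disagreed at a neighbour. So every disagreement can be traced backwards along a *disagreement path* until the path leaves the region. Read forwards in time, such a path never stays at a vertex through a ring of that vertex. It jumps to a neighbour only at a non-oblivious ring of that neighbour.

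A *ring path* of length $j$ is a walk $v_0,\dots,v_j$ together with rings of $v_1,\dots,v_j$ at increasing times. In a time interval of length $t$, the expected number of ring paths of length $j$ that start (or end) at a given vertex is at most
$$(dt)^j/j!\le(edt/j)^j.\tag{2.1}$$

### 2.2. A representation of the gradient

Let $\partial_vg(\sigma)=g(\sigma^{+v})-g(\sigma^{-v})$, and let $\sigma^v$ be $\sigma$ with $v$ flipped. Let $c_v(\sigma)\in[p_0,1]$ be the flip rate at $v$. For a time interval $I$ and a walk $\omega=(v_0,\dots,v_j)$ of length $|\omega|=j\ge0$, define
$$W_I(\omega)=e^{-|I|}\sum_{s_1<\dots<s_j}\ \prod_{i=1}^j\frac{\partial_{v_{i-1}}p_{v_i}}{c_{v_{i-1}}}(X_{s_i-}),\qquad J_I(v,u)=\sum_{\omega:v\to u}W_I(\omega).$$
The first sum is over times in $I$ such that $X$ flips at $v_{i-1}$ at time $s_i$. We write $J_t=J_{[0,t]}$.

The weights are nonnegative because $\beta\ge0$. The weight $W_I(\omega)$ depends only on the trajectory of $X$ on $A(\omega)\times I$, where $A(\omega)$ is the set of vertices within distance one of $\omega$. The matrices $J_I$ multiply over consecutive intervals, and $J_I\ge e^{-|I|}\,\mathrm{Id}$.

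**Lemma 2.1 (Gradient formula).**

*(i) For every function $g$, $\;\partial_vP_tg(x)=\sum_u\mathbb E_x[J_t(v,u)\,\partial_ug(X_t)]$.*

*(ii) For $q,\lambda\ge1$ there is $C=C(q,\lambda,d,p_0)$ such that, for every initial state and every $v$,*
$$\Big\|\sum_{\omega\text{ from }v}\lambda^{|\omega|}W_{[0,t]}(\omega)\Big\|_{L^q}\le e^{Ct}.$$

*Proof.* The generator is $Lg=\sum_w(p_w-\mathbb 1_{\{\sigma_w=+\}})\partial_wg$. The product rule $\partial_v(fh)(\sigma)=f(\sigma)\partial_vh(\sigma)+\partial_vf(\sigma)h(\sigma^v)$ gives
$$\partial_vLg(\sigma)=L\partial_vg(\sigma)-\partial_vg(\sigma)+\sum_{u\sim v}\partial_vp_u(\sigma)\,\partial_ug(\sigma^v).$$
Between flips, $J_s$ decays at rate one. When $w$ flips, $\partial_wp_u/c_w$ times column $w$ is added to column $u$, for each $u\sim w$. Hence $s\mapsto\sum_uJ_s(v,u)\,\partial_uP_{t-s}g(X_s)$ has zero drift, which proves (i).

For (ii), call the sum $Z$, and let $Z(w)$ be the contribution of the walks ending at $w$. A flip at $w$ increases $Z$ by at most $\lambda dp_0^{-1}Z(w)$. It therefore increases $Z^q$ by at most $CZ^{q-1}Z(w)$. Summing over $w$ gives $\frac{\mathrm d}{\mathrm dt}\mathbb EZ^q\le C\,\mathbb EZ^q$. ∎

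Taking $g=\mathbb 1_{\{\sigma_u=+\}}$ shows that $\bar k_t(v,u)$ and $\underline k_t(v,u)$ are the maximum and minimum over $x$ of $\mathbb E_xJ_t(v,u)$. Therefore
$$\bar k_{t+s}\le\bar k_t\bar k_s,\qquad\underline k_{t+s}\ge\underline k_t\underline k_s,\qquad\bar k_t\le e^s\bar k_{t+s}.\tag{2.2}$$
Passing between ordered configurations one spin at a time gives
$$\mathbf 1\underline k_t\le m_t\le\mathbf 1\bar k_t,\qquad e^{-s}m_t\le m_{t+s}\le m_t\bar k_s,\tag{2.3}$$
where the lower bound on $m_{t+s}(u)$ comes from the event that $u$ does not ring. Under (C), the row and column sums of $\bar k_t$ are at most $Ce^{-ct}$ by (2.2) and Lemma 2.1(ii). Hence
$$\|\bar k_t\|_{2\to2}\le Ce^{-ct}.\tag{2.4}$$

When an interval is cut into subintervals, $J$ becomes a sum over tuples $\boldsymbol\omega$ of consecutive walks, one for each subinterval. We write $W(\boldsymbol\omega)$ for the product of their weights and $|\boldsymbol\omega|$ for their total length.

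**Lemma 2.2 (Discarding rare events).** *There is a constant $K$ such that the following holds for all large $s$. Cut $[0,s]$ into at most $s$ subintervals. Let $\mathcal E(\boldsymbol\omega)$ be events that have probability at most $e^{-Ks}$ whenever $|\boldsymbol\omega|\le s^{3/2}$. Then*
$$\Big\|\sum_{\boldsymbol\omega:v\to u}W(\boldsymbol\omega)\mathbb 1_{\mathcal E(\boldsymbol\omega)}\Big\|_{L^2}\le e^{-2s}H(v,u).$$

*Proof.* A walk of length $j$ is the concatenation of at most $2^{j+s}$ tuples. Each of them has weight at most that of the walk, and so has $L^4$ norm at most $e^{Cs}(16d^2)^{-j}$. By Hölder's inequality, the left side is at most
$$2^se^{Cs}\sum_{j\ge|u-v|}(8d)^{-j}\big(e^{-Ks/4}+\mathbb 1_{\{j>s^{3/2}\}}\big).$$
This proves the claim for large $K$. ∎

## 3. From contraction to cut-off: Proof of Theorem 1.4

Assume (C) throughout this section. Define
$$k_t^*(v,u)=\sup\big\{\mathbb E_x[J_t(v,u)\phi(X_t)]:\ x\in\{\pm1\}^V,\ \phi\ge0,\ P_t\phi^2(x)\le1\big\}.$$
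Theorem 1.4 follows from two propositions.

**Proposition 3.1 (Forgetting the initial state).** *For all $t\ge0$, $\;\mathbf 1\bar k_t\le C\,\mathbf 1\underline k_t$.*

**Proposition 3.2 (Decoupling from the final state).** *For all $t\ge0$, $\;\|\mathbf 1k_t^*\|_2\le C\|\mathbf 1\bar k_t\|_2$.*

We prepare their proofs in Sections 3.1 and 3.2, give them in Sections 3.3 and 3.4, and conclude in Section 3.5.

### 3.1. Exponential moments of disagreement sets

For weights $a$ on $V$, write $a(D)=\sum_{v\in D}a_v$ and $f_a(\sigma)=\sum_va_v\mathbb 1_{\{\sigma_v=+\}}$.

**Lemma 3.3 (A Lyapunov function).** *There are constants $\alpha,\kappa,c_1,C>0$ with the following property. For each $A\subseteq V$ there are a function $\Phi$ and weights $a$ with*
$$\mathbb 1_A\le a\le2,\qquad\sum_va_ve^{\alpha\,{\rm dist}(v,A)}\le2|A|,$$
*such that the following holds. Let $Y^+\ge Y^-$ be chains with common inputs, frozen on a set $\mathcal S$. Let $D_t$ be their disagreement set and $\Delta_t=\Phi(Y_t^+)-\Phi(Y_t^-)$. Then $C^{-1}a(D_t)\le\Delta_t\le Ca(D_t)$, and for $0\le\lambda\le\kappa$,*
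$$\mathbb E\,e^{\lambda\Delta_t}\le\exp\big(\lambda e^{-c_1t}\Delta_0+C\lambda\,a(\mathcal S)\big).\tag{3.1}$$

*Proof.* Let $Q$ be $\bar k_{T_0}$ plus $1/(16d)$ times the adjacency matrix. Its row and column sums are at most $1/8$. By Lemma 2.1(ii), $\sum_vQ(v,u)e^{\alpha|u-v|}\le1/4$ for a small constant $\alpha$. Put $a=\sum_{j\ge0}(2Q)^j\mathbb 1_A$. This has the stated properties, and $Qa\le a/2$. In particular, $a_u\le8d\,a_v$ for $u\sim v$.

Let $\Phi=\int_0^{T_0}P_sf_a\,\mathrm ds$. Then $L\Phi=P_{T_0}f_a-f_a$, so
$$\partial_vL\Phi\le(\bar k_{T_0}a)_v-a_v\le-a_v/2.$$
For $s\le T_0$ and any $\theta>0$, Lemma 2.1(ii) gives $\bar k_s(v,u)\le C_\theta\theta^{|u-v|}$. Also
$$|\partial_w\partial_vP_s\mathbb 1_{\{\sigma_u=+\}}|\le\min\{\bar k_s(v,u),\bar k_s(w,u)\}\le C_\theta\theta^{(|u-v|+|u-w|)/2}.$$
Taking $\theta$ small, and using $J_s\ge e^{-s}\mathrm{Id}$ for the lower bound, we get
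$$C^{-1}a_v\le\partial_v\Phi\le Ca_v,\qquad\sum_w\max_\sigma|\partial_w\partial_v\Phi(\sigma)|\le Ca_v.$$

It follows that $\Delta$ is comparable to $a(D)$ and has drift at most $-a(D)/2+Ca(\mathcal S)$. A ring at a vertex $w$ within distance one of $D$ changes $\Delta$ by at most $Ca_w$. At any other vertex $w$ the two chains flip together, and $\Delta$ changes by at most $\sum_{v\in D}\max|\partial_w\partial_v\Phi|$. So the jumps of $\Delta$ are bounded, and their possible sizes sum to at most $Ca(D)$.

Let $\lambda(s)=\lambda e^{-c_1(t-s)}$. The drift of $e^{\lambda(s)\Delta_s}$ is at most
$$\lambda(s)e^{\lambda(s)\Delta_s}\big[c_1\Delta_s-\tfrac12a(D_s)+C\kappa\,a(D_s)+Ca(\mathcal S)\big].$$
For small $c_1$ and $\kappa$, the bracket is at most $Ca(\mathcal S)$. Integrating gives (3.1). ∎

### 3.2. Shielding conditionally on a trajectory

For $S\subseteq V$ and a time $j$, let $\mathcal K(S,j)$ be the event that during $(j,j+1]$ every vertex of $S$ rings, and every ring within distance one of $S$ is oblivious. On this event, no disagreement path located in $S$ at time $j$ continues to time $j+1$.

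**Lemma 3.4 (Conditional killing).** *There is $c_0>0$ such that the following holds. Let $X$ be a chain on $G$, and let $S$ be determined by the past at time $j$. Let $f$ be the number of flips of $X$ within distance one of $S$ during $(j,j+1]$. Conditionally on that past and on the entire trajectory of $X$, the event $\mathcal K(S,j)$ has probability at least $c_0^{|S|+f}$.*

*Proof.* Given the trajectory, the marks of the flips are independent, and each is uniform among the marks giving the observed outcome. So each is oblivious with probability at least $p_0$. The remaining rings form an independent Poisson process. At each vertex, its oblivious rings have rate $p_0$ and its other rings have rate at most one. The conditional probability is therefore at least $p_0^f\,e^{-(d+1)|S|}(1-e^{-p_0})^{|S|}$. ∎

**Lemma 3.5 (Shielding).** *Fix $\epsilon,K'>0$. Let $r$ be large and $|A|\le r^2$. Let $Y^\pm$ be frozen at $\pm$ outside $A_{\epsilon r}$. On $A_{\epsilon r}$, start them either*

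*(a) from the all-$\pm$ configurations at time $-r$, or*

*(b) from a common fixed configuration at time $0$.*

*Then the event that $Y^+$ and $Y^-$ disagree somewhere in $A\times[0,r]$ is contained in a union $\mathcal H\cup\mathcal L$. The event $\mathcal H$ depends only on the inputs between the starting time and $r$. For any chain $X$ on $G$ that runs on these inputs,*
$$\mathbb P(\mathcal H)\le e^{-K'r},\qquad\mathbb P(\mathcal L\mid\text{trajectory of }X)\le1/r.$$

*Proof.* Let $\rho=\lfloor\epsilon_1r\rfloor$, and apply Lemma 3.3 to the set $A_\rho$, with $\mathcal S=V\setminus A_{\epsilon r}$. Since $|A_\rho|\le r^2d^{\rho+1}$, a small $\epsilon_1$ ensures that $a(\mathcal S)\le1/r$. It also ensures that the initial value of $\Delta$ is at most $e^{c_1r/2}$ in case (a). In case (b), this value is at most $Ca(\mathcal S)$.

Let $j$ range over the integers in $[-r/2,r-1]$ in case (a), and in $[0,r-1]$ in case (b). By (3.1), $\mathbb Ee^{\kappa\Delta_j}\le C$ at the first such $j$. Applying (3.1) over unit intervals, starting from the last one, gives
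$$\mathbb E\exp\Big(\kappa(1-e^{-c_1})\sum_j\Delta_j\Big)\le C.$$

Put $S_j=D_j\cap A_\rho$. Let $\xi_j$ be $|S_j|$ plus the number of rings within distance one of $S_j$ during $(j,j+1]$. Given the past, this number is Poisson with mean at most $(d+1)|S_j|$. The exponential martingale of these counts and the Cauchy–Schwarz inequality give $\mathbb E\exp(c\sum_j\xi_j)\le C$.

Let $\ell=\lfloor\epsilon_2r\rfloor$. Define $\mathcal H$ as the event that $\sum_j\xi_j>K_1r$, or that some ring path of length $\rho$ ends in $A$ and takes time at most $\ell+2$, between the starting time and $r$. By the last bound and (2.1), $\mathbb P(\mathcal H)\le e^{-K'r}$ when $K_1$ is large and $\epsilon_2$ is small.

Suppose that $\mathcal H$ fails and that there is a disagreement in $A\times[0,r]$. Traced backwards, its path stays in $A_\rho$ for time $\ell+2$. (In case (b), it cannot end at time $0$ inside $A_\rho$.) So $\mathcal K(S_j,j)$ fails for $\ell$ consecutive values of $j$. At least half of these have $\xi_j\le K_2:=4K_1/\epsilon_2$.

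Let $\mathcal L$ be the event that such a run of $\ell$ values exists. Condition on $X$ and reveal the inputs in time order. By Lemma 3.4, and since every flip is a ring, $\mathcal L$ has conditional probability at most $2r(1-c_0^{K_2})^{\ell/2}\le1/r$. ∎

From now on we take $K'=4K+1$, with $K$ as in Lemma 2.2. When $|A|>r^2$, we let $\mathcal H$ be the sure event and $\mathcal L$ be empty. For $s\le4r$ and $r$ large, a walk of length at most $s^{3/2}$ has $|A(\omega)|\le r^2$. So Lemma 2.2 applies to the events $\mathcal H$ attached to the sets $A(\omega)$.

### 3.3. Forgetting the initial state: Proof of Proposition 3.1

Let $r_*$ be a large constant. For $t<2r_*$, the claim follows from Lemma 2.1(ii) and $\underline k_t\ge e^{-t}\mathrm{Id}$. Otherwise write $t=r_N$, where $r_i=2^ir_0$ and $r_0\in[r_*,2r_*)$. Cut $[0,t]$ into $I_0=[0,r_0]$ and $I_i=[r_{i-1},r_i]$ for $1\le i\le N$.

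Fix $x,v,u$. Then $J_t(v,u)$ is the sum of
$$F=J_{I_0}(v,w)\,W(\boldsymbol\omega)$$
over vertices $w$ and tuples $\boldsymbol\omega=(\omega_1,\dots,\omega_N)$ from $w$ to $u$. Apply Lemma 3.5(a) to $A(\omega_i)\times I_i$, with $r=r_{i-1}$ and $\epsilon=1$. This gives events $\mathcal H_i$ and $\mathcal L_i$. Let $\mathcal H_0=\{Z>M\}$, where $Z=\max_wJ_{I_0}(v,w)/H(v,w)$ and $M$ is a large constant.

Since $F$ is a function of the trajectory, $\sum_i\mathbb E[F;\mathcal L_i]\le\sum_ir_{i-1}^{-1}\,\mathbb EF\le\frac12\mathbb EF$. Let $\mathcal G$ be the event that no $\mathcal H_i$ and no $\mathcal L_i$ occurs. Then
$$\mathbb EF\le2\,\mathbb E[F;\mathcal G]+2\sum_{i=0}^N\mathbb E[F;\mathcal H_i].\tag{3.2}$$

On $\mathcal G$, the weight $W(\boldsymbol\omega)$ is the same for every initial state $y$, since all these chains lie between $Y^-$ and $Y^+$. Choose $y$ to attain $\underline k_t(w,u)$. For fixed $w$, the terms $\mathbb E[F;\mathcal G]$ then sum to at most
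$$MH(v,w)\,\mathbb E_yJ_{[r_0,t]}(w,u)\le Me^{r_0}H(v,w)\,\underline k_t(w,u).$$

For $i\ge1$, use the Markov property at time $r_i$, and apply Lemma 2.2 on $[0,r_i]$. With (2.2), the terms $\mathbb E[F;\mathcal H_i]$ sum to at most
$$e^{-2r_i}(H\bar k_{t-r_i})(v,u)\le e^{-r_i}(H\bar k_t)(v,u).$$
The same bound holds for $i=0$ when $M$ is large, because $\mathbb E[Z;Z>M]\le\mathbb EZ^2/M$.

Summing (3.2) and maximizing over $x$ gives $\bar k_t\le CH\underline k_t+\frac14H\bar k_t$. Multiply on the left by $\mathbf 1$, and use $\mathbf 1H\le2\cdot\mathbf 1$. ∎

### 3.4. Decoupling from the final state: Proof of Proposition 3.2

For $t<2r_*$, the claim again follows from Lemma 2.1(ii). Otherwise define $r_i$ and $N$ as above, and now cut time backwards. Put $t_i=t-r_i$, $I_0=[t_0,t]$, and $I_i=[t_i,t_{i-1}]$ for $1\le i\le N$.

Fix $x,v,u$, and fix $\phi\ge0$ with $P_t\phi^2(x)\le1$. Then $J_t(v,u)\phi(X_t)$ is the sum of
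$$F=W(\boldsymbol\omega)\,J_{I_0}(w,u)\,\phi(X_t)$$
over vertices $w$ and tuples $\boldsymbol\omega=(\omega_N,\dots,\omega_1)$ from $v$ to $w$.

**Two independent chains.** Choose $\epsilon>0$ with $d^\epsilon\le e^{c_1/8}$. For a given tuple, let $\mathcal R$ be the union of the boxes
$$A(\omega_i)_{\epsilon r_{i-1}}\times\big[(t_i-r_{i-1})\vee0,\ t_{i-1}\big],\qquad1\le i\le N.$$
Take an independent second family of inputs. Let $X'$ use the original inputs in $\mathcal R$ and the new ones elsewhere. Let $X''$ use the new inputs in $\mathcal R$ and the original ones elsewhere. Start both from $x$. They are independent, and each has the law of $X$.

**Exceptional events.** Apply Lemma 3.5 in the $i$th box, using case (a) for $i<N$ and case (b) for $i=N$. Outside the resulting events $\mathcal H_i$ and $\mathcal L_i$, the chains $X$ and $X'$ agree on $A(\omega_i)\times I_i$.

Let $h_i$ be the Hamming distance between $X$ and $X''$ at time $t_i$, so that $h_N=0$. Put $b_i=e^{c_1r_i/2}$ and
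$$\mathcal E_i=\mathcal H_i\cup\{h_i\le b_i,\ h_{i-1}>b_{i-1}\},\qquad s_i=r_{i+1}\wedge t\qquad(1\le i\le N).$$

Write $r=r_{i-1}$, and suppose that $\omega_i$ and $\omega_{i-1}$ (when $i\ge2$) have length at most $s_i^{3/2}$. During $I_i$, the inputs of $X$ and $X''$ differ only in boxes $i$ and $i-1$. These have at most $e^{c_1r/4}$ vertices. Bound both chains from above and below by chains frozen at $\pm$ on those vertices, and apply Lemma 3.3 with $A=V$. Since $b_ie^{-c_1r}=1$, on $\{h_i\le b_i\}$ we get
$$\mathbb P(h_{i-1}>b_{i-1}\mid\text{past at time }t_i)\le\exp\big(Ce^{c_1r/4}-ce^{c_1r/2}\big).$$
Consequently, $\mathcal E_i$ has probability at most $e^{-Ks_i}$ given the past at time $t-s_i$.

Fix the walks before time $t-s_i$, and apply Lemma 2.2 conditionally to the later ones. By Cauchy–Schwarz, the later walks from a vertex $w'$ to $u$ contribute at most
$$e^{-2s_i}H(w',u)\,(P_{s_i}\phi^2)^{1/2}(X_{t-s_i}).$$
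Summing over the earlier walks and using the definition of $k^*$ gives
$$\sum_{w,\boldsymbol\omega}\mathbb E[F;\mathcal E_i]\le e^{-2s_i}(k^*_{t-s_i}H)(v,u).\tag{3.3}$$

For the last interval, let $S$ be the set where $X$ and $X''$ differ at time $t_0$. Let $f$ count the flips of $X$ within distance one of $S$ during $(t_0,t_0+1]$. Put $s_0=r_0$ and
$$\mathcal E_0=\{J_{I_0}(w,u)>MH(w,u)\}\cup\{h_0\le b_0,\ f>M\}.$$
Given the past at time $t_0$, the probability of $\mathcal E_0$ tends to zero uniformly as $M\to\infty$. By Hölder's inequality and Lemma 2.1(ii), (3.3) also holds for $i=0$ when $M$ is a large constant.

**The main term.** Let $\mathcal G$ be the event that no $\mathcal E_i$ and no $\mathcal L_i$ occurs. As in (3.2),
$$\mathbb EF\le2\,\mathbb E[F;\mathcal G]+2\sum_i\mathbb E[F;\mathcal E_i].$$
On $\mathcal G$ we have $h_0\le b_0$ and $f\le M$, and $W(\boldsymbol\omega)$ equals the weight $W'$ computed from $X'$. The weight $W'$ is determined at time $t_0$. After that time $X$ and $X''$ use the same inputs, so they coalesce on $\mathcal K(S,t_0)$. Lemma 3.4 gives
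$$\begin{aligned}\mathbb E[F;\mathcal G]&\le MH(w,u)\,\mathbb E\big[W'\phi(X_t);\,h_0\le b_0,\ f\le M\big]\\&\le Mc_0^{-b_0-M}H(w,u)\,\mathbb E\big[W'\phi(X''_t)\big]\\&\le CH(w,u)\,\mathbb EW(\boldsymbol\omega).\end{aligned}$$
The last step uses the independence of $X'$ and $X''$, and $P_t\phi(x)\le1$.

Summing, and using $\bar k_{t_0}\le e^{r_0}\bar k_t$, we obtain
$$k_t^*\le C\bar k_tH+2\sum_{i=0}^Ne^{-2s_i}k^*_{t-s_i}H.$$
Let $U$ be the supremum of $\|\mathbf 1k_s^*\|_2/\|\mathbf 1\bar k_s\|_2$ over a bounded range $0\le s\le T$. It is finite by Lemma 2.1(ii). By (2.2) and $\|H\|_{2\to2}\le2$, it satisfies $U\le C+4U\sum_ie^{-r_i}\le C+U/2$. So $U\le2C$, whatever the value of $T$. ∎

### 3.5. Total variation bounds: Completion of the proof of Theorem 1.4

We use the standard identity
$$\operatorname{Var}_x g(X_t)=\int_0^tP_{t-s}\Big[\sum_vc_v(\partial_vP_sg)^2\Big](x)\,\mathrm ds.\tag{3.4}$$

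**Upper bound.** Let $0\le g\le1$. For $s\le1$, Lemma 2.1 gives $\sum_u(\partial_uP_1g)^2\le CP_{1-s}\sum_u(\partial_uP_sg)^2$. Integrating over $s$ and using (3.4), we get $\sum_u(\partial_uP_1g)^2\le C$ everywhere.

Interpolate between configurations $x$ and $y$ by switching each spin independently with probability $p$. Differentiating in $p\in[0,1]$ gives
$$\begin{aligned}|P_{t+1}g(x)-P_{t+1}g(y)|&\le\max_z\sum_v|\partial_vP_{t+1}g(z)|\\&\le\max_z\sum_u(\mathbf 1k_t^*)(u)\big[P_t(\partial_uP_1g)^2(z)\big]^{1/2}\le C\|\mathbf 1k_t^*\|_2.\end{aligned}$$
By Propositions 3.1 and 3.2 and (2.3), this is at most $C\|m_{t+1}\|_2$. For $t\le1$ the upper bound in (1.1) is trivial, since $\|m_t\|_2\ge e^{-1}$.

**Lower bound.** Take $g=f_a$ with $a=m_t$. Its means at time $t$ from the all-plus and all-minus states differ by $\|m_t\|_2^2$. So one of them differs from $\mu(g)$ by at least half of this. By (3.4) and (2.4), the variance of $g$ is at most $C\|m_t\|_2^2$ at all times, and hence also under $\mu$. Chebyshev's inequality completes the proof of (1.1).

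By (2.3) and (2.4), we have $\frac12\log n\le t_m\le C\log(2n)$ and
$$\mathsf d(t_m+s)\le Ce^{-cs},\qquad\mathsf d(t_m-s)\ge1-Ce^{-cs}\quad(0\le s\le t_m).\tag{3.5}$$

**Discrete time.** Let $P$ be the discrete kernel, so that $P_t=e^{nt(P-\mathrm{Id})}$. Since $d_n$ is decreasing,
$$\mathsf d(t)\le d_n(k)+\mathbb P(\mathrm{Poi}(nt)<k).$$
For $t=k/n+1=O(\log n)$, the last term is $O(\log n/n)$. With (3.5), this gives the lower bound in (1.2).

For the upper bound, write $P=p_0\mathrm{Id}+(1-p_0)\tilde P$, with $\tilde P$ stochastic. Then $P^k$ and $P_{k/n}$ are binomial and Poisson mixtures of the powers of $\tilde P$. Their weights satisfy
$$\mathrm{Bin}_{k,1-p_0}(j)=\mathrm{Poi}_{(1-p_0)k}(j)\,\frac{\mathrm{Poi}_{p_0k}(k-j)}{\mathrm{Poi}_k(k)}\le C\,\mathrm{Poi}_{(1-p_0)k}(j).$$
So for $k=\lceil n(t_m+s)\rceil$, the law $P^k(x,\cdot)$ is the sum of a measure bounded by $C\mu$ and a measure of mass at most $Ce^{-cs}$.

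The eigenvalues of $P$ are nonnegative, since $P$ is an average of orthogonal projections. The nontrivial ones are at most $1-c/n$, by (3.5). Hence $d_n(k+\lceil sn\rceil)\le Ce^{-cs}$, which proves (1.2). ∎

## 4. Contraction in the uniqueness regime: Proof of Theorem 1.5

For part (i), note that $\partial_vp_u\le\tanh\beta$ for $u\sim v$. Hence $\bar k_t\le\exp(t(\tanh\beta\cdot\mathrm{Adj}-\mathrm{Id}))$, where $\mathrm{Adj}$ is the adjacency matrix. The row and column sums of this matrix are at most $e^{-(1-d\tanh\beta)t}$, which proves (i).

In the rest of the section we assume (U) and prove (ii). Section 4.1 shows that disagreements decay in time. Sections 4.2–4.4 show that they also decay along each path, fast enough to sum over all paths.

### 4.1. Spatial mixing and the extremal chains

In a finite tree with some pinned spins, call a vertex *defective* if it is pinned or does not have degree $d$.

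**Lemma 4.1 (Influences on trees).** *There are $\theta\in(0,1/(d-1))$ and $K_0$ such that changing a pinned spin $u$ changes the marginal at $w$ by at most $\beta\theta^j$. Here $j$ counts the interior vertices of the path from $w$ to $u$ that are at distance more than $K_0$ from every defective vertex.*

*Proof.* Root the tree at $w$. The effective fields obey $h_z=B+\sum_{z'\text{ child of }z}\psi(h_{z'})$, with $h_z=\pm\infty$ at pinned vertices. The marginal at $w$ is $(1+\tanh h_w)/2$.

Under (U), the increasing map $h\mapsto B+(d-1)\psi(h)$ has a unique fixed point $h^\star$, and $(d-1)\psi'(h^\star)<1$. For $\beta<\beta_c$, this is because the map is a contraction. For $B>\hat B_c$, there is no fixed point on $(-\infty,0]$, and the map is concave on $[0,\infty)$ and positive at $0$. Negative $B$ is symmetric.

Choose $\theta\in(\psi'(h^\star),1/(d-1))$. Choose $K_0$ so that $\psi'\le\theta$ between the $K_0$th iterates of $-\infty$ and $+\infty$. Changing $u$ changes the field at its parent by $2\beta$. On the way to $w$, this change is multiplied by at most $\theta$ at each of the $j$ vertices, and by at most one elsewhere. ∎

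The next lemma follows the argument of Mossel and Sly [13]; see also [3, Section 5.2].

**Lemma 4.2 (Decay in time).** *There are $R_1,c_2,C$ such that $\max_um_t(u)\le Ce^{-c_2t}$ on every $d$-regular graph whose balls of radius $R_1$ contain at most one cycle.*

*Proof.* Pin the sphere of radius $R_1$ around $v$. For $u$ on the sphere, let $a_u$ be the largest change in the marginal at $v$ caused by changing $u$.

By Weitz's theorem ([18]; see [13, Lemma 13]), this marginal equals the root marginal on the tree of self-avoiding walks from $v$. In that tree, copies of pinned vertices keep their spins, and walks closing a cycle end in leaves with prescribed spins. Here there are at most two such leaves and at most two copies of $u$. Lemma 4.1 gives $a_u\le C\theta^{R_1}$, so $\sum_ua_u\le1/4$ for large $R_1$.

After time $t$, suppress all updates at distance at least $R_1$ from $v$. By the censoring inequality [16], this makes the all-plus chain stochastically larger and the all-minus chain stochastically smaller. If the two chains agree on the ball at time $t$, they continue to agree there. Otherwise, after time $s$ each is within $\delta(s)$ of its conditional equilibrium, where $\delta(s)\to0$. Hence
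$$m_{t+s}(v)\le\Big(\sum_ua_u+2d^{R_1+1}\delta(s)\Big)\max_um_t(u)\le\tfrac12\max_um_t(u)$$
for a large constant $s$. ∎

### 4.2. Crossing one segment

Let $R$ be a large integer, and put $\ell=R^3$. Let $\mathsf T$ be the complete $(d-1)$-ary tree with root $o_1$ and $\rho>R^6$ levels. Give the root an external parent $o_0$, and fix a ray $o_1,o_2,\dots$. Let $\mathsf T_j$ denote the first $j$ levels. In Sections 4.2 and 4.3, $\mu_{\mathsf T}$ and $P_t$ refer to $\mathsf T$, with $o_0$ and the children of the leaves frozen at $+$.

Martinelli, Sinclair and Weitz [12, Theorem 1.2] proved that the log-Sobolev constant of the dynamics on a complete tree with plus boundary is bounded below uniformly in the depth, for all $\beta$ and $B$. Adding $o_0$ changes the measure and the rates by bounded factors, so the same holds here. By hypercontractivity [4, 5], $\|P_t\phi\|_{1+(p-1)e^{ct}}\le\|\phi\|_p$ for $p>1$. Markov's inequality then gives, for $0\le\phi\le1$,
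$$\mu_{\mathsf T}\big(P_t\phi>e\,\mu_{\mathsf T}(\phi)^{1/p}\big)\le\exp\big(-(p-1)e^{ct}\big).\tag{4.1}$$

**Lemma 4.3 (Crossing from a good configuration).** *There is a set $\mathcal B\subset\{\pm1\}^{\mathsf T_\ell}$ with $\mu_{\mathsf T}(\mathcal B)\le e^{-R^7}$ such that the following holds, uniformly in $\rho$. Suppose that two processes use the same inputs on $\mathsf T_\ell$, start there from the same configuration outside $\mathcal B$, and behave arbitrarily elsewhere. Then they disagree at $o_R$ by time $R^2$ with probability at most $\theta^{R-o(R)}$.*

*Proof.* For $z\in\{\pm1\}^{\mathsf T}$, start two chains from $z$, with $o_i$ frozen at $+$ in one and at $-$ in the other. Let $\chi_i(z)$ be the probability that they disagree at $o_R$ by time $R^2$.

Take $i=\lceil R/\sqrt{\log R}\rceil$. For $z\sim\mu_{\mathsf T}$, monotonicity lets us bound the two chains below $o_i$ by the stationary chains for $\mu_{\mathsf T}(\cdot\mid\sigma_{o_i}=\pm)$. A disagreement at $o_R$ is present at time zero or just after one of its rings. So Lemma 4.1 gives
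$$\mu_{\mathsf T}(\chi_i)\le C(1+R^2)\theta^{R-i}.$$

A disagreement from $o_0$ reaches $o_i$ by time $\sqrt R$ with probability at most $(e\sqrt R/i)^i=o(\theta^R)$. If it does not, the two chains agree at $o_i$ and below it at that time. From then on, they lie between the chains defining $\chi_i$. Hence
$$\chi_0\le P_{\sqrt R}\chi_i+o(\theta^R).$$
Apply (4.1) with $p=1+1/R$. For some $\delta_R=\theta^{R-o(R)}$, it gives $\mu_{\mathsf T}(\chi_0>\delta_R)\le\exp(-e^{c\sqrt R}/R)\le e^{-R^7}$.

Let $\mathcal B$ consist of the configurations on $\mathsf T_\ell$ all of whose extensions have $\chi_0>\delta_R$. A configuration outside $\mathcal B$ has an extension with $\chi_0\le\delta_R$. By monotonicity, the two chains from that extension bound the two given processes at $o_R$, unless a ring path joins level $\ell+1$ to $o_R$ by time $R^2$. By (2.1), this has probability at most $e^{-R^3}$. ∎

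### 4.3. Bad configurations in disjoint segments

Let $\mathsf R$ be $\mathsf T$ with $o_{\ell+1}$ and its descendants removed. Apart from its deep boundary, $\mathsf R$ is attached to the outside by only two edges. The next lemma rests on this fact.

**Lemma 4.4 (Bad configurations are rare).** *For large $R$, there are $\rho$ and $T_2$ such that the following holds. Suppose that a $d$-regular graph contains $k$ disjoint induced copies of $\mathsf R$, and let $R^5+T_2\le s_1\le\dots\le s_k$. From any initial state, the probability that, for every $i$, the chain on the $i$th copy of $\mathsf T_\ell$ visits $\mathcal B$ during $[s_i,s_i+1]$ is at most $e^{-kR^4/2}$.*

*Proof.* Put $T_1=R^5$ and $\mathsf R'=\mathsf R\cap\mathsf T_{R^6}$.

**Step 1: arbitrary outside behaviour.** For $z\in\{\pm1\}^{\mathsf R'}$, define an event $\mathcal E(z)$ of the inputs on $\mathsf R\times[0,T_1+1]$. It occurs if some initial state extending $z$, with some behaviour of the spins outside $\mathsf R$, leads to a visit to $\mathcal B$ during $[T_1,T_1+1]$.

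Except with probability $e^{-T_1}$, the vertices $o_1$ and $o_\ell$ ring at most $10T_1$ times in total, and no ring path joins level $R^6$ to $\mathsf T_\ell$. In that case, the trajectory on $\mathsf T_\ell$ is determined by $z$, the inputs, and the outcomes at $o_1$ and $o_\ell$. Given the ring times and all other marks, the chain on $\mathsf T$ produces any prescribed outcomes at these two vertices with probability at least $p_0^{10T_1}$. Therefore, for every extension $\hat z$ of $z$ to $\mathsf T$,
$$\mathbb P(\mathcal E(z))\le p_0^{-10T_1}P_{T_1}\phi(\hat z)+e^{-T_1}.$$
Here $\phi(y)$ is the probability that the chain on $\mathsf T$ from $y$ visits $\mathcal B$ by time one.

Stationarity gives $\mu_{\mathsf T}(\phi)\le(1+|\mathsf T_\ell|)e^{-R^7}$. Let $\mathcal Q=\{z:\mathbb P(\mathcal E(z))>2e^{-T_1}\}$. By (4.1) with $p=2$, we have $\mu_{\mathsf T}(\mathcal Q)\le\exp(-e^{cR^5})$.

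Let $\mathcal Q^+$ be the set of configurations within Hamming distance $e^{R^4}$ of $\mathcal Q$. Each flip changes the probability of a configuration by a factor at most $1/p_0$. So
$$\mu_{\mathsf T}(\mathcal Q^+)\le(C|\mathsf R'|)^{e^{R^4}}\mu_{\mathsf T}(\mathcal Q)\le e^{-R^5}.$$

**Step 2: the state at time $s_i-T_1$.** On the $i$th copy of $\mathsf R$, run chains $Y^\pm$ from the all-$\pm$ states at time $s_i-T_1-T_2$, with all outside spins frozen at $\pm$. They bound the true chain from above and below.

By Lemma 4.1, the marginals of their two equilibrium measures at $w\in\mathsf R'$ differ by at most
$$C\theta^{|w-o_0|}+C\theta^{|w-o_{\ell+1}|}+C(d-1)^\rho\theta^{\rho-R^6}.$$
Choose $\rho$ so large that the sum over $w\in\mathsf R'$ is bounded by a constant independent of $R$. Then choose $T_2$ so large that at time $s_i-T_1$ both chains are within $e^{-R^7}$ of equilibrium.

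Let $\mathcal A_i$ be the event that, at this time, $Y^+$ and $Y^-$ differ at more than $e^{R^4}$ vertices of $\mathsf R'$, or $Y^+|_{\mathsf R'}\in\mathcal Q^+$. The equilibrium of $Y^+$ is the marginal of $\mu_{\mathsf T}(\cdot\mid\sigma_{o_{\ell+1}}=+)$, which is at most $p_0^{-1}$ times that of $\mu_{\mathsf T}$. Markov's inequality and Step 1 give $\mathbb P(\mathcal A_i)\le Ce^{-R^4}$. Outside $\mathcal A_i$, the true state $z_i$ on $\mathsf R'$ at time $s_i-T_1$ is not in $\mathcal Q$.

**Step 3: combining the copies.** A visit in copy $i$ implies either $\mathcal A_i$ or
$$\mathcal A_i'=\{z_i\notin\mathcal Q\}\cap\mathcal E(z_i),$$
where $\mathcal E(z_i)$ refers to the inputs of copy $i$ after time $s_i-T_1$. Fix one of these two events for each $i$.

Take the largest $i$ for which $\mathcal A_i'$ was chosen. Condition on all inputs except those of copy $i$ after time $s_i-T_1$. This determines $z_i$ and all the other chosen events, because the $s_i$ are ordered. So we may remove $\mathcal A'_i$ and gain a factor $2e^{-T_1}$. After repeating this, only events $\mathcal A_i$ remain, and these are independent. The total probability is at most $(Ce^{-R^4}+2e^{-T_1})^k\le e^{-kR^4/2}$. ∎

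### 4.4. Decay along a path: Completion of the proof of Theorem 1.5(ii)

Let $G$ be $d$-regular, with at most one cycle in each ball of radius $R_0$. Couple the chains from $x^{+v}$ and $x^{-v}$. Let $\tau(w)$ be the first time that they disagree at $w$. Fix $\theta_1\in(\theta,1/(d-1))$.

**Proposition 4.5 (Decay along a path).** *For every $\Lambda\ge1$ there is $r_1$, independent of $R_0$, such that the following holds. Let $v=v_0,\dots,v_r$ be a self-avoiding path with $r_1\le r\le R_0/2$. Let $\mathcal P$ be the event that $\tau(v_0)<\dots<\tau(v_r)\le\Lambda r$ and that, until $\tau(v_r)$, all disagreements are within distance $R_0/2$ of $v$. Then $\mathbb P(\mathcal P)\le\theta_1^r$.*

*Proof.* Choose $\eta>0$ with $\theta^{1-5\eta}<\theta_1$. Then choose $R$ large, take $\rho$ and $T_2$ from Lemma 4.4, and finally take $r_1>\rho$ large. Put $N=\lfloor r/R\rfloor$ and $\tau_j=\tau(v_{jR})$. We discard four kinds of indices $j<N$.

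*Irregular indices.* If the ball of radius $R_0$ around $v$ has a cycle, remove an edge $e$ of that cycle which is not on the path. In the resulting tree, every vertex hangs from a unique vertex of the path. Let $\mathsf U_j$ be the set hanging from $v_{jR+1},\dots,v_{jR+\ell}$.

Call $j$ regular if $jR+\ell<r$ and $\mathsf U_j$ contains no endpoint of $e$. There are $O(R^2)\le\eta N$ irregular indices. For regular $j$, the set $\mathsf U_j$ contains an induced copy of $\mathsf R$ with $o_i=v_{jR+i}$. Inside the ball, $\mathsf U_j$ can be entered only through $v_{jR+1}$ or $v_{jR+\ell}$. So on $\mathcal P$, the two chains agree on $\mathsf U_j$ at time $\tau_j$.

*Slow indices.* On $\mathcal P$, at most $\Lambda r/R^2\le\eta N$ indices have $\tau_{j+1}-\tau_j>R^2$.

*Early indices.* Discard the indices $j<\eta N$. On $\mathcal P$, if a later index has $\tau_j<R^5+T_2+1$, then at least $\eta r/2$ consecutive vertices of the path ring in order by that time. By (2.1), this has probability at most $\theta_1^r/3$ for large $r$.

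*Bad indices.* Call a regular index $j$ bad if $\tau_j\ge R^5+T_2+1$ and, at time $\tau_j$, the chain from $x^{+v}$ is in $\mathcal B$ on the corresponding copy of $\mathsf T_\ell$. If $\eta N$ indices are bad, then $\lceil\eta N/R^2\rceil$ of them are at mutual distance at least $R^2$. Their sets $\mathsf U_j$ are disjoint.

There are at most $2^N$ choices for these indices. On $\mathcal P$, there are at most $(C\Lambda R)^N$ choices for the nondecreasing sequence of their times $\lfloor\tau_j\rfloor$. By Lemma 4.4, the probability of $\mathcal P$ together with $\eta N$ bad indices is at most
$$(2C\Lambda R)^Ne^{-\eta NR^2/2}\le\theta_1^r/3.$$

Outside these two exceptional events, on $\mathcal P$ at least $(1-5\eta)N$ indices remain. For each of them, at time $\tau_j$ the chains agree on the copy of $\mathsf T_\ell$ and are not in $\mathcal B$. Within time $R^2$ they then disagree at $o_R$. Apply Lemma 4.3 at the successive stopping times $\tau_j$, and sum over the possible sets of indices. The probability is at most
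$$2^N\theta^{(R-o(R))(1-5\eta)N}\le\theta_1^r/3.\qquad∎$$

We now verify (C). Choose $\Lambda\ge1$ with $d^{1/\Lambda}<e^{c_2}$. For large $T_0$, put $r_0=\lceil T_0/\Lambda\rceil\ge r_1$, and let $R_0$ be a large even integer.

Suppose that the chains disagree at $u$ at time $T_0$. The first disagreement at any vertex other than $v$ is caused by a neighbour that disagreed earlier. So there is a self-avoiding path from $v$ to $u$ along which $\tau$ increases. Unless a ring path of length $R_0/2$ starts at $v$, this path has length at most $R_0/2$ and all disagreements stay within that distance of $v$. Lemma 4.2, Proposition 4.5 and (2.1) therefore give
$$\bar k_{T_0}(v,u)\le Ce^{-c_2T_0}\mathbb 1_{\{|u-v|<r_0\}}+\sum_{\substack{\omega:v\to u\text{ self-avoiding}\\|\omega|\ge r_0}}\theta_1^{|\omega|}+\Big(\frac{edT_0}{j}\Big)^j,$$
where $j=\max\{R_0/2,|u-v|\}$.

The right side is symmetric in $u$ and $v$. Summed over $u$, the first two terms give at most $Cd^{r_0}e^{-c_2T_0}+C((d-1)\theta_1)^{r_0}$. This tends to zero as $T_0\to\infty$. For fixed $T_0$, the sum of the third term tends to zero as $R_0\to\infty$. This proves (C). ∎

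## 5. Location of the cut-off: Proof of Theorem 1.3

By (G1) and Theorem 1.5(ii), whp $G_n$ satisfies (C) with a fixed $T_0$. In view of Theorem 1.4, it remains to identify $t_m$.

### 5.1. The decay rate on the tree: Proof of Theorem 1.3(i)

On $\mathbb T_d$, define $\bar k_t$ and $\underline k_t$ using a supremum and an infimum. Their entries depend only on $|u-v|$. Let $\bar\lambda(t)$ and $\underline\lambda(t)$ be their row sums.

By (2.1), these kernels and $m_t^{\mathbb T}$ are the limits of the corresponding quantities on $d$-regular graphs of girth tending to infinity, and the tails of the sums are uniformly small. Such graphs satisfy (C). So (2.2), (2.3) and Proposition 3.1 pass to the limit. Thus $\bar\lambda$ is submultiplicative, $\underline\lambda$ is supermultiplicative, and
$$e^{-t}\le\underline\lambda(t)\le m_t^{\mathbb T}\le\bar\lambda(t)\le C\underline\lambda(t),\qquad\bar\lambda(t)\le Ce^{-ct}.$$
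By Fekete's lemma, the two functions have a common exponential decay rate $\gamma_\star\in(0,1]$, and $\underline\lambda(t)\le e^{-\gamma_\star t}\le\bar\lambda(t)$. Hence $\underline\lambda(t)$, $m_t^{\mathbb T}$ and $\bar\lambda(t)$ are all within a constant factor of $e^{-\gamma_\star t}$. ∎

### 5.2. Transfer to the random graph: Proof of Theorem 1.3(ii)

Let $t_\star=c_\star\log n$, so that $\sqrt n\,e^{-\gamma_\star t_\star}=1$. Let $j$ be a large even constant. Put $T=t_\star/j$ and $\ell=\lceil C_1T\rceil$, where $C_1$ is a large constant depending only on $d$. Let $\mathcal D$ be the set of vertices whose ball of radius $3\ell$ is not a tree. By (G2), whp $|\mathcal D|\le n^{C/j}$, with $C$ independent of $j$.

Fix $u\notin\mathcal D$. For $|v-u|\le\ell$, the entries $(v,u)$ and $(u,v)$ of $\bar k_T$ and $\underline k_T$ differ from their tree values by at most $(edT/2\ell)^{2\ell}$, by (2.1). On both graphs, the entries with $|v-u|>\ell$ sum to at most $\sum_{i>\ell}(edT/i)^i$. For large $C_1$, the total error is $O(e^{-2T})=o(e^{-\gamma_\star T})$.

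Define the symmetric matrix $k(v,u)=\min\{\underline k_T(v,u),\underline k_T(u,v)\}$. For large $n$, we obtain
$$\mathbf 1\bar k_T\le Ce^{-\gamma_\star T}\mathbf 1+\mathbb 1_{\mathcal D},\qquad\mathbf 1k\mathbf 1^{\mathsf T}\ge c\,ne^{-\gamma_\star T}.\tag{5.1}$$

Iterate the first inequality $j$ times, and use (2.2)–(2.4). This gives
$$\|m_{t_\star}\|_2\le\|\mathbf 1\bar k_T^{\,j}\|_2\le C^j\Big(1+je^{-c(j-1)T}\sqrt{|\mathcal D|}\Big).$$
Since $(j-1)T\ge t_\star/2$, the second term in parentheses tends to zero when $j$ is a large enough constant.

For the lower bound, $k$ is symmetric and $j$ is even. Jensen's inequality for its spectral measure, together with (2.2), (2.3) and (5.1), gives
$$\sqrt n\,\|m_{t_\star}\|_2\ge\sum_um_{t_\star}(u)\ge\mathbf 1k^j\mathbf 1^{\mathsf T}\ge n\Big(\frac{\mathbf 1k\mathbf 1^{\mathsf T}}n\Big)^j\ge c^j\sqrt n.$$

So whp $\|m_{t_\star}\|_2$ lies between two positive constants. By (2.3) and (2.4), $\|m_{t+s}\|_2\le Ce^{-cs}\|m_t\|_2$ for all $s,t\ge0$. Therefore $|t_m-t_\star|\le C$ whp. Inserting this in (1.2) completes the proof. ∎
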